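\documentclass{amsart}

\usepackage{parskip}
\usepackage[a4paper,margin=1.2in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\s}{\mathbb{S}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Exp}{Exp}

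\numberwithin{equation}{section}

\title{Sharp lower bounds for the M\"obius cross energy of two closed curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A non-split link in $\R^3$ has M\"obius cross energy at least $2\pi^2$. This was conjectured by Freedman--He--Wang and proved by Agol--Marques--Neves using min-max theory.

We extend this inequality in two directions. We first show that the potential of any closed curve in $\R^n$, $n\geqslant3$, defines a complete $\mathrm{CAT}(1)$ metric on its complement. From this we obtain the Freedman--He--Wang inequality in every dimension. We also obtain a sharp isoperimetric inequality between the energy and the fractional linking number of two curves in $\R^4$, with all cases of equality. Second, we prove that a link in $\R^3$ with linking number $k$ has energy at least $2\pi^2|k|$ if one component lies on a plane or a sphere, which is optimal for every $k$. For arbitrary links we improve the constant in the classical bound $4\pi|k|$, but we do not determine the best one.
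\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}

This paper is about lower bounds for the \emph{M\"obius cross energy} of two disjoint closed curves $\gamma,\eta\colon\T\to\R^n$, where $\T\coloneqq\R/2\pi\Z$:
\begin{equation*}
E(\gamma,\eta)\coloneqq\int_{\T\times\T}\frac{|\gamma'(s)|\,|\eta'(t)|}{|\gamma(s)-\eta(t)|^2}\,\dd s\,\dd t.
\end{equation*}
It is the interaction term of the knot energy of O'Hara \cite{O1991}. Freedman--He--Wang \cite{FHW1994} observed that it is invariant under M\"obius transformations, and this holds in every dimension.

In $\R^3$, the Gauss formula for the linking number gives
\begin{equation}\label{eq:gauss}
E(\gamma,\eta)\geqslant4\pi\,|\lk(\gamma,\eta)|.
\end{equation}
It was conjectured in \cite{FHW1994} that the least energy of a non-split link is $2\pi^2$, the energy of the standard Hopf link. He \cite{H2002} interpreted the Euler--Lagrange equation geometrically and showed that a minimizer is isotopic to the Hopf link. Agol--Marques--Neves \cite{AMN2016} then proved the conjecture with the min-max theory developed for the Willmore conjecture \cite{MN2014}. Recently, Li--Li \cite{LL2026} showed that $2\pi^2$ is an isolated critical value.

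The theorem of \cite{AMN2016} leaves two natural questions open.
\begin{enumerate}
\item What is the sharp inequality for curves in $\R^n$ when $n\geqslant4$? The proof in \cite{AMN2016} uses sweepouts of $\s^3$ by surfaces, and so relies on codimension one. The corresponding question for the Willmore energy is the subject of the recent preprint \cite{W2026}.
\item What is the least energy of a link in $\R^3$ with linking number $k$?
\end{enumerate}
To our knowledge, no sharp bound has been published for two curves that do not lie in a common $3$-sphere, and \eqref{eq:gauss} is the best published bound when $|k|\geqslant2$. We answer the first question. We answer the second one when a component is planar or spherical, and obtain only a partial result for general links.

\subsection{Curves in higher dimensions}

Let $\gamma$ be a non-constant closed Lipschitz curve in $\R^n$, not necessarily simple. We write $\s^n=\R^n\cup\{\infty\}$ and set
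\begin{equation}\label{eq:def-V}
M_\gamma\coloneqq\s^n\setminus\gamma(\T),\qquad V_\gamma(x)\coloneqq\frac1\pi\int_\T\frac{|\gamma'(s)|\,\dd s}{|\gamma(s)-x|^2},\qquad g_\gamma\coloneqq V_\gamma^2\,|\dd x|^2.
\end{equation}
As in \cite{FHW1994,H2002}, the energy is a length in this metric:
\begin{equation}\label{eq:E-length}
E(\gamma,\eta)=\pi\,\ell_{g_\gamma}(\eta).
\end{equation}
Our main result bounds the geometry of $g_\gamma$ independently of $\gamma$.

\begin{theorem}\label{th:CAT}
Let $n\geqslant3$. The Riemannian manifold $(M_\gamma,g_\gamma)$ is complete, its sectional curvature is at most $1$, and its injectivity radius is at least $\pi$. In particular, it is a $\mathrm{CAT}(1)$ space.
\end{theorem}

Both bounds are attained when $\gamma$ is a round circle, since $M_\gamma$ is then isometric to $\Hy^2\times\s^{n-2}$.

The proof has three steps. The curvature at $x$ is determined by the covariance matrix of the curve obtained by inverting $\gamma$ at $x$, and Wirtinger's inequality bounds it by $1$. Next, the kernel $|x|^{-2}$ is superharmonic for $n\geqslant4$, so a short loop can be translated to infinity while remaining short. Finally, the homotopy argument of Klingenberg \cite{K1995} turns these two facts into a bound on the injectivity radius.

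For $n\geqslant4$ a single loop cannot link $\gamma$, but a family of loops can. We view $\s^{n-2}$ as the unit sphere of $\R^{n-3}\times\C$. A map $\Phi$ defined on $\s^{n-2}$ is then swept out by the loops
\begin{equation*}
\eta_z(t)\coloneqq\Phi\left(z,\sqrt{1-|z|^2}\,\ee^{\ii t}\right),\qquad z\in\R^{n-3},\ |z|\leqslant1.
\end{equation*}
The following is the Freedman--He--Wang inequality in dimension $n$.

\begin{theorem}\label{th:FHW}
Let $n\geqslant3$.
\begin{enumerate}
\item If $E(\gamma,\eta)<2\pi^2$, then $\eta$ lies in the interior of a smoothly embedded closed $n$-ball of $\s^n$ which is disjoint from $\gamma$.
\item Let $\Phi\colon\s^{n-2}\to\R^n\setminus\gamma(\T)$ be continuous, with every $\eta_z$ Lipschitz. If $\Phi$ is not null-homotopic in $M_\gamma$, then $E(\gamma,\eta_z)\geqslant2\pi^2$ for some $z$. The constant $2\pi^2$ is optimal for every $n$.
\end{enumerate}
\end{theorem}

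For $n=3$, this recovers the known inequality of \cite{AMN2016}, without min-max theory and without \cite{H2002}.

In $\R^4$ there is also a sharp inequality for a single pair of curves. We integrate the Gauss form of $\gamma$ over a disc $f$ bounded by $\eta$:
\begin{equation}\label{eq:intro-lambda}
\lambda(\gamma,\eta)\coloneqq\frac1{2\pi^2}\int_{\T}\int_{\mathbb D}\frac{\det\big(\gamma(s)-f(y),\gamma'(s),\partial_1f(y),\partial_2f(y)\big)}{|\gamma(s)-f(y)|^4}\,\dd y\,\dd s\mod 1.
\end{equation}
We call $\lambda\in[0,1)$ the \emph{fractional linking number}. It does not depend on $f$ and it varies continuously under translations of $\eta$. If both curves lie in $\R^3$, it equals $\frac12\lk(\gamma,\eta)$ modulo $1$. These facts are proved in Section~\ref{sec:form}.

\begin{theorem}\label{th:iso}
Let $\gamma,\eta$ be disjoint non-constant closed Lipschitz curves in $\R^4$, and let $\lambda=\lambda(\gamma,\eta)$. Then
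\begin{equation}\label{eq:iso}
E(\gamma,\eta)\geqslant4\pi^2\sqrt{\lambda(1-\lambda)}.
\end{equation}
Equality holds if and only if a M\"obius transformation maps $\gamma$ and $\eta$ to the circles $\{|z|=1\}\times\{0\}$ and $\{0\}\times\{|z|=r\}$ of $\C\times\C$, each traversed once, for some $r>0$.
\end{theorem}

Thus the Hopf link, which corresponds to $r=1$ and $\lambda=\frac12$, belongs to a one-parameter family of extremal pairs. Every value $\lambda\in(0,1)$ occurs in this family.

\subsection{Higher linking numbers}

By a \emph{link} we mean two disjoint simple closed Lipschitz curves in $\R^3$. A curve that winds $k$ times close to one component of the standard Hopf link has energy close to $2\pi^2k$ with the other component. We show that one cannot do better if a component is planar or spherical, whatever its shape.

\begin{theorem}\label{th:planar}
Let $(\gamma,\eta)$ be a link such that $\gamma$ lies on a plane or on a round $2$-sphere. Then
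\begin{equation}\label{eq:planar}
E(\gamma,\eta)\geqslant2\pi^2\,|\lk(\gamma,\eta)|.
\end{equation}
For every $k\geqslant1$, the infimum of $E$ among such links with $|\lk|=k$ is $2\pi^2k$. It is not attained if $k\geqslant2$.
\end{theorem}

The proof constructs a $1$-Lipschitz map from $(M_\gamma,g_\gamma)$ to the circle out of hyperbolic harmonic measure.

We have not been able to decide whether \eqref{eq:planar} holds for all links. In that generality we only prove that the constant in \eqref{eq:gauss} is not optimal, even asymptotically.

\begin{proposition}\label{pr:general}
There is a universal constant $c>4\pi$ such that $E(\gamma,\eta)\geqslant c\,|\lk(\gamma,\eta)|$ for every link.
\end{proposition}

\textbf{Structure of the paper:} Section~\ref{sec:prelim} contains the basic properties of $g_\gamma$ and the classical results that we use. In Section~\ref{sec:geometry}, we prove Theorems~\ref{th:CAT} and~\ref{th:FHW}. In Section~\ref{sec:four}, we define the fractional linking number and prove Theorem~\ref{th:iso}. In Section~\ref{sec:linking}, which is independent of Sections~\ref{sec:geometry} and~\ref{sec:four}, we prove Theorem~\ref{th:planar} and Proposition~\ref{pr:general}.

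\textbf{Notation:} All curves are Lipschitz, and lengths are counted with multiplicity. The curve $\gamma$ is always non-constant, and we write $M,V,g$ for $M_\gamma,V_\gamma,g_\gamma$. Euclidean length is denoted by $\ell$, and length for $g$ by $\ell_g$. The conformal factor of a M\"obius transformation $T$ is denoted by $|T'|$.

\section{Preliminaries}\label{sec:prelim}

\subsection{The metric associated with a curve}

For $x\in\R^n\setminus\gamma(\T)$, we define the inversion $I_x(y)\coloneqq(y-x)/|y-x|^2$ and the \emph{inverted curve} $\gamma_x\coloneqq I_x\circ\gamma$. Since $|\gamma_x'|=|\gamma'|/|\gamma-x|^2$, we have
\begin{equation}\label{eq:V-length}
\ell(\gamma_x)=\pi V(x).
\end{equation}

\begin{lemma}\label{lm:covariance}
Let $T$ be a M\"obius transformation which is finite on $\gamma(\T)\cup\{x\}$. There is $b\in\R^n$ such that
\begin{equation*}
(T\circ\gamma)_{T(x)}=|T'(x)|^{-2}\,\dd T(x)\,\gamma_x+b.
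\end{equation*}
\end{lemma}

\begin{proof}
The M\"obius transformation $I_{T(x)}\circ T\circ I_x^{-1}$ fixes $\infty$, so it is a similarity. Its linear part is read off from the expansion $I_{T(x)}(T(y))=|T'(x)|^{-2}\,\dd T(x)\,I_x(y)+O(1)$ as $y\to x$.
\end{proof}

Together with \eqref{eq:V-length}, this gives $V_{T\circ\gamma}(T(x))\,|T'(x)|=V_\gamma(x)$. Hence $g$ extends to a smooth metric at $\infty$, and $T$ is an isometry from $M_\gamma$ onto $M_{T\circ\gamma}$. In particular, when studying a given curve in $M$, we may assume that it avoids $\infty$. For $n\geqslant3$ the manifold $M$ is connected, because $\gamma(\T)$ has zero $(n-1)$-dimensional measure.

\begin{lemma}\label{lm:complete}
The metric $g$ is complete.
\end{lemma}

\begin{proof}
Let $D\coloneqq\diam\gamma(\T)$ and assume that $d\coloneqq\dist(x,\gamma(\T))\leqslant D$. We follow $\gamma$ by arclength for a time $D$, starting from a point nearest to $x$. This gives
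\begin{equation*}
V(x)\geqslant\frac1\pi\int_0^{D}\frac{\dd s}{(d+s)^2}\geqslant\frac1{2\pi d}.
\end{equation*}
Thus a path of finite $g$-length stays at a positive distance from $\gamma(\T)$. We conclude by compactness of $\s^n$.
\end{proof}

\subsection{The round circle}\label{sec:circle}

Assume that $\gamma$ is a round circle traversed once. We send it to the line $\R\times\{0\}$ by a M\"obius transformation. The integral in \eqref{eq:def-V} becomes $V=1/\rho$, where $\rho$ is the distance to the line. In cylindrical coordinates,
\begin{equation*}
g=\frac{\dd x_1^2+\dd\rho^2}{\rho^2}+g_{\s^{n-2}},\qquad\text{that is,}\qquad M=\Hy^2\times\s^{n-2}.
\end{equation*}
The M\"obius transformations preserving the circle act as the product of the isometry groups of the two factors. We call the spheres $\{p\}\times\s^{n-2}$ the \emph{fibres}. For $\gamma(s)=(\ee^{\ii s},0)\in\C\times\R^{n-2}$, the set $(\{0\}\times\R^{n-2})\cup\{\infty\}$ is a fibre, on which $V(x)=2/(1+|x|^2)$.

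\subsection{Classical results}\label{sec:classical}

We use the following facts from comparison geometry. Let $N$ be a complete Riemannian manifold with sectional curvature at most $1$, and let $B_p\subset T_pN$ be the open ball of radius $\pi$.

\begin{enumerate}
\item[(C1)] The map $\Exp(p,v)\coloneqq(p,\exp_pv)$ is a local diffeomorphism on $\bigcup_pB_p$. A piecewise $\mathrm C^1$ path from $p$ of length $l<\pi$ has a unique lift to $B_p$ under $\exp_p$ starting at $0$, and the lift stays in $\{|v|\leqslant l\}$. This follows from the Rauch comparison theorem and the Gauss lemma, see \cite{K1995}.
\item[(C2)] If the injectivity radius of $N$ is at least $\pi$, then $N$ is $\mathrm{CAT}(1)$. This is Alexandrov's patchwork argument, see \cite[Chapter II.4]{BH1999}.
\item[(C3)] Let $\eta$ be a closed curve of length $l<2\pi$ in a $\mathrm{CAT}(1)$ space. There are a closed convex set $D$ of perimeter $l$, contained in an open hemisphere of $\s^2$, and a $1$-Lipschitz map $f$ from $D$ to the space which sends $\partial D$ to $\eta$ preserving arclength. This is Reshetnyak's majorization theorem \cite{R1968}, see also \cite[Chapter 9]{AKP2024}.
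\end{enumerate}

We also use the following inequalities for closed curves. We refer to \cite{O1978} for the first three and to \cite{H1971} for the last one.

\begin{enumerate}
\item[(I1)] For a closed curve of length $l$ in $\R^n$, the mean square distance to its barycentre, both taken with respect to arclength, is at most $l^2/4\pi^2$ (Wirtinger's inequality).
\item[(I2)] A closed curve of length $l>0$ in $\R^2$ satisfies $\left|\oint x_1\,\dd x_2-x_2\,\dd x_1\right|\leqslant l^2/2\pi$. Equality holds exactly for circles traversed once.
\item[(I3)] A Jordan domain of $\s^2$ with area $A$ and perimeter $l$ satisfies $l^2\geqslant A(4\pi-A)$. Equality holds exactly for spherical caps.
\item[(I4)] A closed curve of length at most $2\pi$ in $\s^2$ lies in a closed hemisphere.
\end{enumerate}

\section{Geometry of the complement of a curve}\label{sec:geometry}

\subsection{Curvature}

In this section, we express the curvature of $g$ in terms of the inverted curve. Computations of this type, for conformal metrics defined by Patterson--Sullivan measures, are due to Nayatani \cite{N1997}. What is specific to our setting is that the measure is the arclength of a closed curve.

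\begin{proposition}\label{pr:curvature}
Let $x\in\R^n\setminus\gamma(\T)$ and let $e_1,\ldots,e_n$ be an orthonormal basis of $\R^n$. Let $v_i$ be the variance of $\gamma_x\cdot e_i$ with respect to normalized arclength on $\gamma_x$. The sectional curvature of $g$ at $x$ in the plane spanned by $e_1,e_2$ is
\begin{equation}\label{eq:curvature}
K=\frac4{V(x)^2}\left(\sum_{i\geqslant3}v_i-v_1-v_2\right).
\end{equation}
In particular, $|K|\leqslant1$ on $M$.
\end{proposition}

\begin{proof}
We write $w\coloneqq\gamma_x$ and $w_i\coloneqq w\cdot e_i$. We denote by $\av{\cdot}$ the mean with respect to arclength on $\gamma_x$, and set $c\coloneqq\av w$. Differentiating in $x$, we have
\begin{equation*}
\partial_i|\gamma-x|^{-2}=2w_i\,|\gamma-x|^{-2},\qquad\partial_i^2|\gamma-x|^{-2}=\left(8w_i^2-2|w|^2\right)|\gamma-x|^{-2}.
\end{equation*}
Hence $\vp\coloneqq\log V$ satisfies
\begin{equation*}
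\partial_i\vp=2c_i,\qquad\partial_i^2\vp=8\av{w_i^2}-2\av{|w|^2}-4c_i^2.
\end{equation*}
The formula for the curvature of a conformal metric gives
\begin{align*}
V^2K&=-\partial_1^2\vp-\partial_2^2\vp+(\partial_1\vp)^2+(\partial_2\vp)^2-|\nabla\vp|^2\\
&=4\left(\av{|w|^2}-|c|^2\right)-8\left(\av{w_1^2}-c_1^2\right)-8\left(\av{w_2^2}-c_2^2\right),
\end{align*}
which is \eqref{eq:curvature}. By (I1) and \eqref{eq:V-length}, we have $\sum_iv_i\leqslant\ell(\gamma_x)^2/4\pi^2=V(x)^2/4$. This proves $|K|\leqslant1$ away from $\infty$, and at $\infty$ by continuity.
\end{proof}

\subsection{Contracting short loops}

We call a closed curve in $M$ \emph{short} if its $g$-length is less than $2\pi$. The next lemma is where the dimension $n\geqslant4$ helps.

\begin{lemma}\label{lm:shrink}
Let $n\geqslant4$ and let $\eta$ be a non-constant closed curve in $\R^n\setminus\gamma(\T)$.
\begin{enumerate}
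\item If $\eta$ is short, then it can be contracted to a point through short curves, by a path of translations followed by a path of homotheties.
\item If $n=4$, there is a sequence $a_j\to0$ with $\ell_g(\eta+a_j)<\ell_g(\eta)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We consider the function $h\colon\R^n\to(0,\infty]$ given by
\begin{equation*}
h(a)\coloneqq\frac1\pi\int_{\T\times\T}\frac{|\gamma'(s)|\,|\eta'(t)|}{|\gamma(s)-\eta(t)-a|^2}\,\dd s\,\dd t.
\end{equation*}
Let $Z\coloneqq\gamma(\T)-\eta(\T)$. Outside of the compact set $Z$, the function $h$ is smooth and $h(a)=\ell_g(\eta+a)$. It is superharmonic there, since $\Delta|x|^{-2}=2(4-n)|x|^{-4}$.

If $a\in Z$, we parametrize $\gamma$ and $\eta+a$ by arclength starting from a common point. The integrand is then at least $(|s|+|t|)^{-2}$ near $(0,0)$, so $h(a)=\infty$. By Fatou's lemma, $h$ tends to $\infty$ at every point of $Z$.

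Assume that $h(0)<2\pi$, and let $U$ be the connected component of the open set $\{h<2\pi\}$ that contains $0$. Its closure is disjoint from $Z$, and $h=2\pi$ on $\partial U$. If $U$ were bounded, the minimum principle would give $h(0)\geqslant2\pi$. Hence $U$ is unbounded, and we can join $0$ inside $U$ to a point $a$ with $|a|$ as large as we wish. For $|a|$ large and $0\leqslant\tau\leqslant1$, we have
\begin{equation*}
\ell_g(\tau\eta+a)\leqslant\frac{4\,\ell(\gamma)\,\ell(\eta)}{\pi|a|^2}<2\pi.
\end{equation*}
This proves the first statement.

If $n=4$, then $h$ is harmonic outside of $Z$. If it had a local minimum at $0$, it would be constant on a connected component of $\R^4\setminus Z$. This is impossible, because that component has a boundary point in $Z$.
\end{proof}

\subsection{The injectivity radius}

In this section, we prove Theorem~\ref{th:CAT}. Claim~\ref{cl:lift} below is a version of Klingenberg's long homotopy lemma \cite{K1995} for free homotopies, see also Bowditch \cite{B1995} for metric spaces. We include its proof.

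\begin{proof}[Proof of Theorem~\ref{th:CAT}]
By Lemma~\ref{lm:complete}, Proposition~\ref{pr:curvature}, (C1) and (C2), it remains to show that $\exp_p$ is injective on $B_p$ for every $p\in M$.

We first assume $n\geqslant4$. We say that a loop $\eta\colon[0,1]\to M$ \emph{lifts} if $\eta=\exp_{\eta(0)}\circ\,\tilde\eta$ for a continuous path $\tilde\eta$ in $B_{\eta(0)}$ with $\tilde\eta(0)=\tilde\eta(1)=0$.

\begin{claim}\label{cl:lift}
Every short piecewise $\mathrm C^1$ loop lifts.
\end{claim}

\begin{proof}
We may assume that the loop is non-constant and avoids $\infty$. Let $(\eta_\tau)_{0\leqslant\tau\leqslant1}$ be the contraction given by Lemma~\ref{lm:shrink}. These loops are short and piecewise $\mathrm C^1$, and $\ell_g(\eta_\tau|_{[0,t]})$ is continuous in $(\tau,t)$. The constant loop $\eta_1$ lifts. Hence it suffices to show that the property of lifting is locally constant in $\tau$.

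Fix $\tau_0$, and choose $t_0$ dividing $\eta_{\tau_0}$ into two arcs of equal length. For $\tau$ in a compact interval $J$ which is a neighbourhood of $\tau_0$, both $\eta_\tau|_{[0,t_0]}$ and $\eta_\tau|_{[t_0,1]}$ have length at most some $l<\pi$. Using (C1), we lift the first arc, and the second arc traversed backwards, to $B_{\eta_\tau(0)}$ starting at $0$. Let $v(\tau)$ and $w(\tau)$ be the endpoints of these lifts. By uniqueness of lifts, $\eta_\tau$ lifts if and only if $v(\tau)=w(\tau)$.

All these lifts stay in a compact subset of $\bigcup_pB_p$, on which $\Exp$ is a local diffeomorphism. Hence $v$ and $w$ are continuous. They are two lifts under $\Exp$ of the same path $\tau\mapsto(\eta_\tau(0),\eta_\tau(t_0))$. Therefore they agree either everywhere on $J$ or nowhere on $J$.
\end{proof}

Let $v,w\in B_p$ with $\exp_pv=\exp_pw$. The geodesic $t\mapsto\exp_p(tv)$ followed by the reverse of $t\mapsto\exp_p(tw)$ is a loop of length $|v|+|w|<2\pi$. By Claim~\ref{cl:lift}, it has a closed lift based at $0$. By uniqueness of lifts, this closed lift begins with the segment from $0$ to $v$ and ends with the segment from $w$ to $0$. Hence $v=w$.

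If $n=3$, we regard $\gamma$ as a curve in $\R^4$. The formula for $V$ is unchanged. The manifold $\s^3\setminus\gamma(\T)$ is the fixed point set of the reflection $x_4\mapsto-x_4$, which is an isometry of $\s^4\setminus\gamma(\T)$. It is therefore totally geodesic, and its exponential map is a restriction of the one just considered.
\end{proof}

\subsection{The Freedman--He--Wang inequality in every dimension}

\begin{proof}[Proof of Theorem~\ref{th:FHW}]
If $E(\gamma,\eta)<2\pi^2$, then $\eta$ is short by \eqref{eq:E-length}. Choose $r$ with $\ell_g(\eta)/2<r<\pi$. The curve $\eta$ lies in the open $g$-ball of radius $r$ centred at $\eta(0)$. By Theorem~\ref{th:CAT}, the closure of this ball is a smoothly embedded $n$-ball in $M$. This proves the first statement.

Assume now that $E(\gamma,\eta_z)<2\pi^2$ for every $z$. For $(z,\zeta)\in\s^{n-2}$, we set $\Psi(z,\zeta)\coloneqq\eta_z(0)$. The points $\Phi(z,\zeta)$ and $\Psi(z,\zeta)$ both lie on the short loop $\eta_z$, so their distance is less than $\pi$. By Theorem~\ref{th:CAT}, the map $\Exp$ is a diffeomorphism from $\bigcup_pB_p$ onto the set of pairs of points at distance less than $\pi$. Hence minimizing geodesics give a homotopy from $\Phi$ to $\Psi$. Since $\Psi$ factors through the closed unit ball of $\R^{n-3}$, the map $\Phi$ is null-homotopic.

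Finally, let $\gamma$ be a round circle and let $\Phi$ be an isometry onto a fibre of $\Hy^2\times\s^{n-2}$ which avoids $\infty$. Then $\Phi$ is not null-homotopic, and $E(\gamma,\eta_z)=2\pi^2\sqrt{1-|z|^2}\leqslant2\pi^2$.
\end{proof}

\section{An isoperimetric inequality in dimension four}\label{sec:four}

Throughout this section, $n=4$.

\subsection{The fractional linking number}\label{sec:form}

The \emph{Gauss form} of $\gamma$ is the $2$-form on $\R^4\setminus\gamma(\T)$ given by
\begin{equation}\label{eq:omega}
\omega_x(v,w)\coloneqq\frac1{2\pi^2}\int_\T\frac{\det(\gamma-x,\gamma',v,w)}{|\gamma-x|^4}\,\dd s=\frac1{2\pi^2}\int_\T\det(\gamma_x,\gamma_x',v,w)\,\dd s.
\end{equation}
The two expressions agree because $\gamma_x'-\gamma'/|\gamma-x|^2$ is parallel to $\gamma_x$.

The second integral does not change when $\gamma_x$ is translated. By Lemma~\ref{lm:covariance}, a M\"obius transformation $T$ therefore pulls back the Gauss form of $T\circ\gamma$ to $\pm\omega$, according to whether it preserves or reverses the orientation. In particular, $\omega$ extends smoothly to $M$.

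Let $S$ be a Lipschitz $2$-cycle in $\R^4\setminus\gamma(\T)$. Since $\s^3$ has volume $2\pi^2$, the integral $\int_S\omega$ is, up to sign, the degree of the map
\begin{equation*}
\T\times S\to\s^3,\qquad(s,x)\mapsto\frac{\gamma(s)-x}{|\gamma(s)-x|},
\end{equation*}
which is the linking number of $\gamma$ and $S$. Thus $\omega$ is closed and has integer periods on $M$.

Every closed curve $\eta$ in $\R^4\setminus\gamma(\T)$ bounds a Lipschitz disc there. Indeed, the lines joining a point of $\gamma$ to a point of $\eta$ cover a set of measure zero, and the cone over $\eta$ from any point outside this set misses $\gamma$. We can now restate \eqref{eq:intro-lambda}.

\begin{defi}
For a closed curve $\eta$ in $M$, the number $\lambda(\gamma,\eta)\in[0,1)$ is the fractional part of $\int f^*\omega$, where $f$ is any Lipschitz disc in $M$ bounded by $\eta$.
\end{defi}

M\"obius transformations preserve $\lambda(1-\lambda)$. Translating the disc shows that $\lambda(\gamma,\eta+a)\in\R/\Z$ is continuous in $a$ near $0$.

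\begin{remark}
Assume that $\gamma$ and $\eta$ lie in $\R^3$, and let $\Sigma_\pm$ be the cones over $\eta$ from $(0,0,0,\pm1)$. The reflection $x_4\mapsto-x_4$ exchanges them and changes the sign of $\omega$. The cycle $\Sigma_+-\Sigma_-$ crosses $\R^3$ along $\eta$, so its linking number with $\gamma$ is $\pm\lk(\gamma,\eta)$. Hence $2\int_{\Sigma_+}\omega=\pm\lk(\gamma,\eta)$, and $\lambda=\frac12\lk(\gamma,\eta)$ modulo $1$.
\end{remark}

We denote by $\|\omega\|(x)$ the maximum of $|\omega_x(v,w)|$ over all $g$-orthonormal pairs $v,w$.

\begin{lemma}\label{lm:comass}
We have $4\pi\|\omega\|\leqslant1$ on $M$. If equality holds at one point, then $\gamma$ is a round circle traversed once. In that case, $\pm4\pi\omega$ is the area form of the second factor of $\Hy^2\times\s^2$.
\end{lemma}

\begin{proof}
We may assume that the point $x$ is finite. Let $v,w$ be orthonormal for the Euclidean metric, and let $P$ be the plane orthogonal to both. Up to sign, $\int\det(\gamma_x,\gamma_x',v,w)\,\dd s$ is the integral in (I2) for the projection of $\gamma_x$ to $P$. By (I2) and \eqref{eq:V-length},
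\begin{equation*}
|\omega_x(v,w)|\leqslant\frac1{2\pi^2}\,\frac{\ell(\gamma_x)^2}{2\pi}=\frac{V(x)^2}{4\pi}.
\end{equation*}
Equality holds exactly when $\gamma_x$ is a circle parallel to $P$, traversed once. Then $\gamma$ is also a circle traversed once.

Conversely, let $\gamma$ be such a circle. In the coordinates of Section~\ref{sec:circle}, the circle $\gamma_x$ is parallel to the plane $P$ spanned by $\partial_{x_1}$ and $\partial_\rho$. By \eqref{eq:omega}, $\omega_x(v,\cdot)=0$ for $v\in P$, and equality holds above on $P^\perp$. This identifies $\omega$.
\end{proof}

\subsection{Proof of the inequality}

For $0\leqslant l\leqslant2\pi$, let $a(l)\in[0,\frac12]$ be the solution of $l=4\pi\sqrt{a(1-a)}$. We denote $\delta(\eta)\coloneqq\min(\lambda,1-\lambda)$, where $\lambda=\lambda(\gamma,\eta)$.

\begin{lemma}\label{lm:filling}
Let $\eta$ be a closed curve in $M$ of length $l<2\pi$. Let $\kappa$ be the maximum of $4\pi\|\omega\|$ on the closed $g$-ball of radius $\pi$ centred at $\eta(0)$. Then $\delta(\eta)\leqslant\kappa\,a(l)$.
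\end{lemma}

\begin{proof}
By Theorem~\ref{th:CAT}, we can apply (C3). Let $f\colon D\to M$ be the resulting map, and let $A<2\pi$ be the area of $D$. By (I3), we have $A\leqslant4\pi a(l)$. Since $f$ is $1$-Lipschitz, its image lies in the ball of the statement, and
\begin{equation}\label{eq:chain}
\delta(\eta)\leqslant\left|\int_Df^*\omega\right|\leqslant\frac{\kappa A}{4\pi}\leqslant\kappa\,a(l).\qedhere
\end{equation}
\end{proof}

We now prove \eqref{eq:iso}. By \eqref{eq:E-length}, it states that $l\coloneqq\ell_g(\eta)$ satisfies
\begin{equation}\label{eq:iso-length}
l\geqslant4\pi\sqrt{\delta(\eta)\,(1-\delta(\eta))}.
\end{equation}
This is clear if $l\geqslant2\pi$. If $l<2\pi$, Lemmas~\ref{lm:comass} and~\ref{lm:filling} give $\delta(\eta)\leqslant a(l)$, which is \eqref{eq:iso-length}.

\subsection{The case of equality}

For the two circles in Theorem~\ref{th:iso}, Section~\ref{sec:circle} and Lemma~\ref{lm:comass} give
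\begin{equation*}
E=\frac{4\pi^2r}{1+r^2},\qquad\lambda(1-\lambda)=\frac{r^2}{(1+r^2)^2}.
\end{equation*}
So equality holds. Conversely, assume that equality holds in \eqref{eq:iso-length}. Then $0<l\leqslant2\pi$ and $\delta(\eta)=a(l)>0$.

\begin{claim}
The curve $\gamma$ is a round circle traversed once.
\end{claim}

\begin{proof}
Otherwise, by Lemma~\ref{lm:comass}, we have $4\pi\|\omega\|\leqslant\kappa<1$ on the closed ball of radius $\pi+1$ centred at $\eta(0)$, which is compact by Lemma~\ref{lm:complete}. If $l<2\pi$, Lemma~\ref{lm:filling} gives $\delta(\eta)\leqslant\kappa\,a(l)<a(l)$, a contradiction.

If $l=2\pi$, then $\delta(\eta)=\frac12$. By Lemma~\ref{lm:shrink}, there are $a_j\to0$ such that $\eta+a_j$ is short. Lemma~\ref{lm:filling} gives $\delta(\eta+a_j)\leqslant\kappa/2$ for large $j$. This contradicts the continuity of $\lambda$.
\end{proof}

We can thus write $M=\Hy^2\times\s^2$ and $\eta=(\eta_1,\eta_2)$. By Lemma~\ref{lm:comass}, replacing $\eta_1$ by a constant does not change $\lambda$. It strictly decreases the length unless $\eta_1$ is constant. Hence $\eta_1$ is constant, by \eqref{eq:iso-length}. We now show that $\eta_2$ is a circle traversed once.

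\underline{Case 1: $l<2\pi$.} All the inequalities in \eqref{eq:chain} are equalities, with $\kappa=1$. By (I3), the set $D$ is a spherical cap. The second component $f_2\colon D\to\s^2$ of $f$ is $1$-Lipschitz, and its Jacobian equals $1$ almost everywhere or $-1$ almost everywhere. So $\dd f_2$ is almost everywhere a linear isometry with a fixed orientation. It follows that $f_2$ is holomorphic or antiholomorphic in the interior of $D$. It is therefore a smooth local isometry, and hence the restriction of an isometry of $\s^2$. Thus $\eta_2$ is a circle traversed once.

\underline{Case 2: $l=2\pi$.} By (I4), the curve $\eta_2$ lies in a closed hemisphere. Let $(\theta,\phi)$ be polar coordinates centred at its pole. The form $\beta\coloneqq(1-\cos\theta)\,\dd\phi$ is a smooth primitive of the area form on the hemisphere. Its norm is $\tan(\theta/2)\leqslant1$, with equality only on the equator. Since $\lambda=\frac12$, we have $\int_{\eta_2}\beta\in2\pi+4\pi\Z$, and therefore $|\int_{\eta_2}\beta|\geqslant2\pi=l$. This forces $\eta_2$ to run once along the equator without turning back.

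Finally, the M\"obius transformations preserving $\gamma$ act transitively on the circles of a given length that are contained in fibres. Every length in $(0,2\pi]$ is of the form $4\pi r/(1+r^2)$. The proof of Theorem~\ref{th:iso} is complete.

\section{Energy and linking number in dimension three}\label{sec:linking}

\subsection{Links with a planar component}

In this section, we prove Theorem~\ref{th:planar}. After a M\"obius transformation, we may assume that $\gamma$ lies in the plane $\C\times\{0\}$ of $\R^3=\C\times\R$ and bounds a Jordan domain $\Omega\subset\C$.

For $z\in\C$ and $h>0$, we consider the hyperbolic harmonic measure of $\Omega$,
\begin{equation*}
m(z,h)\coloneqq\frac1\pi\int_\Omega\frac{h^2}{\left(|\zeta-z|^2+h^2\right)^2}\,|\dd\zeta|^2\in(0,1),
\end{equation*}
and we define $u(z,h)\in(0,\pi)$ by
\begin{equation}\label{eq:def-u}
\cos u=1-2m.
\end{equation}
Thus $u$ is the angular radius of a round cap with the same visual area as $\Omega$. The first inequality below is a Schwarz lemma for hyperbolic harmonic functions, in the spirit of Burgeth \cite{B1992}.

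\begin{lemma}\label{lm:gradient}
For $h>0$, we have
\begin{equation}\label{eq:gradient}
h\,|\nabla u|\leqslant\sin u\leqslant h\,V.
\end{equation}
The second inequality is strict everywhere unless $\gamma$ is a circle.
\end{lemma}

\begin{proof}
The three quantities are invariant under horizontal translations and dilations, so we may assume that $(z,h)=(0,1)$. Let
\begin{equation*}
\sigma(\zeta)\coloneqq\frac{\left(2\zeta,\,|\zeta|^2-1\right)}{1+|\zeta|^2}\in\s^2
\end{equation*}
be the inverse stereographic projection, whose conformal factor is $2/(1+|\zeta|^2)$. The domain $S\coloneqq\sigma(\Omega)$ has area and perimeter
\begin{equation*}
|S|=4\pi m=2\pi(1-\cos u),\qquad\ell(\partial S)=\int_\gamma\frac{2\,|\dd\zeta|}{1+|\zeta|^2}=2\pi V.
\end{equation*}
Hence (I3) gives $V\geqslant\sin u$, with equality only if $\gamma$ is a circle.

The gradient in $(z,h)$ of the logarithm of the kernel $h^2/(|\zeta-z|^2+h^2)^2$ at $(0,1)$ is $2\sigma(\zeta)$. Therefore, for every unit vector $e$,
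\begin{equation*}
\nabla m\cdot e=\frac1{2\pi}\int_S\xi\cdot e\ \dd A(\xi).
\end{equation*}
Among subsets of $\s^2$ of area $|S|$, this integral is largest for the cap of angular radius $u$ centred at $e$, for which it equals $\pi\sin^2u$. Thus $|\nabla m|\leqslant\frac12\sin^2u$. By \eqref{eq:def-u}, we obtain $|\nabla u|=2|\nabla m|/\sin u\leqslant\sin u$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:planar}]
The kernel defining $m$ is an approximate identity as $h\to0$. Hence $u$ extends continuously by $\pi$ on $\Omega$ and by $0$ on $\C\setminus\overline\Omega$. We obtain a continuous map
\begin{equation*}
U\colon\R^3\setminus\gamma(\T)\to\R/2\pi\Z,\qquad U(z,h)\coloneqq\begin{cases}u(z,h)&\text{if }h\geqslant0,\\-u(z,-h)&\text{if }h\leqslant0.\end{cases}
\end{equation*}
By Lemma~\ref{lm:gradient}, $|\nabla U|\leqslant V$ off the plane $\{h=0\}$. Since $U$ and $V$ are continuous, $U$ is locally Lipschitz, with local Lipschitz constant at most $V(x)$ at each point $x$.

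The group $H_1(\R^3\setminus\gamma(\T))$ is identified with $\Z$ by the linking number. It is generated by a loop that crosses the plane exactly twice, once in $\Omega$ and once outside of $\overline\Omega$. The map $U$ has degree $\pm1$ on such a loop. Hence $U\circ\eta$ has degree $\pm\lk(\gamma,\eta)$, and
\begin{equation}\label{eq:calibration}
2\pi\,|\lk(\gamma,\eta)|\leqslant\int_\T|(U\circ\eta)'|\,\dd t\leqslant\int_\T V(\eta)\,|\eta'|\,\dd t=\frac{E(\gamma,\eta)}\pi.
\end{equation}
This is \eqref{eq:planar}.

To see that it is optimal, let $\gamma$ be a circle, so that $M=\Hy^2\times\s^1$. In the disc model of $\Hy^2$, centred at a point whose fibre avoids $\infty$, we set $\eta_\eps(t)\coloneqq(\eps\,\ee^{\ii t},\ee^{\ii kt})$. This is a simple curve with linking number $\pm k$, and $E(\gamma,\eta_\eps)\to2\pi^2k$ as $\eps\to0$.

Assume finally that equality holds in \eqref{eq:planar} with $|\lk|=k\geqslant1$. The curve $\eta$ has positive length off the plane, so Lemma~\ref{lm:gradient} and \eqref{eq:calibration} show that $\gamma$ is a circle. Then $\eta$ is a curve of length $2\pi k$ in $\Hy^2\times\s^1$ whose second component has degree $\pm k$. Its first component must be constant. Since $\eta$ is simple, $k=1$.
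\end{proof}

\subsection{Arbitrary links}

In this section, we prove Proposition~\ref{pr:general}. The point is that the Gauss integrand cannot be close to the energy density on a whole pair of arcs.

We parametrize $\gamma$ and $\eta$ by arclength and regard them as periodic maps on $\R$. Let $P\subset\R^2$ be a period rectangle. We denote
\begin{equation*}
r(s,t)\coloneqq|\gamma(s)-\eta(t)|,\qquad j(s,t)\coloneqq\det\left(\gamma'(s),\eta'(t),\frac{\gamma(s)-\eta(t)}{r(s,t)}\right)\leqslant1.
\end{equation*}
Reversing $\eta$ if necessary, the Gauss formula reads
\begin{equation}\label{eq:deficit}
E(\gamma,\eta)-4\pi\,|\lk(\gamma,\eta)|=\int_P\frac{1-j}{r^2}.
\end{equation}
For $p\in\R^2$, let $Q_p$ be the square centred at $p$ with sides of length $r(p)/2$ parallel to the axes. Since $r$ is $1$-Lipschitz in each variable,
\begin{equation}\label{eq:comparable}
\tfrac12r(p)\leqslant r\leqslant\tfrac32r(p)\qquad\text{on }Q_p.
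\end{equation}

\begin{claim}\label{cl:defect}
There is a universal $\eps_0\in(0,1)$ such that the mean of $1-j$ over $Q_p$ is at least $\eps_0$ for every $p$.
\end{claim}

\begin{proof}
Assume not. After translating and rescaling, we obtain unit-speed curves $\gamma_i,\eta_i$ on $[-\frac14,\frac14]$, with $\eta_i(0)=0$ and $|\gamma_i(0)|=1$, such that the mean of $j_i$ tends to $1$. Up to a subsequence, they converge uniformly to $1$-Lipschitz curves $\gamma_\infty,\eta_\infty$, and the derivatives converge weakly-$*$. The products $\gamma_i'(s)\otimes\eta_i'(t)$ then converge weakly-$*$ on the square, because the two factors depend on different variables. By \eqref{eq:comparable}, the third vector in $j_i$ converges uniformly. Hence $j_\infty=1$ almost everywhere.

This means that $\gamma_\infty'(s)$, $\eta_\infty'(t)$ and $(\gamma_\infty(s)-\eta_\infty(t))/r_\infty(s,t)$ are orthonormal for almost every $(s,t)$. In particular, $r_\infty$ is constant. Integrating, we also see that $\gamma_\infty(s)-\gamma_\infty(0)$ is orthogonal to $\eta_\infty(t)-\eta_\infty(0)$ for all $s,t$. As the ambient dimension is $3$, one of the two curves lies on a line. It also lies on a sphere centred at a point of the other curve. It is therefore constant, which contradicts the fact that it has unit speed.
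\end{proof}

By Claim~\ref{cl:defect}, Fubini's theorem and periodicity,
\begin{equation*}
\eps_0\,E(\gamma,\eta)\leqslant\int_P\frac4{r(p)^4}\int_{Q_p}(1-j(q))\,\dd q\,\dd p=\int_P(1-j(q))\int_{\{p\in\R^2:\,q\in Q_p\}}\frac{4\,\dd p}{r(p)^4}\,\dd q.
\end{equation*}
If $q\in Q_p$, then $\frac23r(q)\leqslant r(p)\leqslant2r(q)$ by \eqref{eq:comparable}, and $p$ lies in the square of side $r(q)$ centred at $q$. Hence the inner integral is at most $4\,(3/2)^4\,r(q)^{-2}\leqslant21\,r(q)^{-2}$. With \eqref{eq:deficit}, we obtain
\begin{equation*}
\eps_0\,E(\gamma,\eta)\leqslant21\,\big(E(\gamma,\eta)-4\pi\,|\lk(\gamma,\eta)|\big).
\end{equation*}
This proves Proposition~\ref{pr:general} with $c=4\pi/(1-\eps_0/21)$.

\begin{remark}
The best constant in Proposition~\ref{pr:general} lies in $(4\pi,2\pi^2]$, and its value remains open. If it is smaller than $2\pi^2$, then by Theorems~\ref{th:FHW} and~\ref{th:planar} a link violating \eqref{eq:planar} has $|\lk|\geqslant2$ and has no component lying on a plane or a sphere.
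\end{remark}

\begin{thebibliography}{99}

\bibitem{AMN2016} I.~Agol, F.~C. Marques and A.~Neves, \emph{Min-max theory and the energy of links}, J. Amer. Math. Soc. \textbf{29} (2016), 561--578.

\bibitem{AKP2024} S.~Alexander, V.~Kapovitch and A.~Petrunin, \emph{Alexandrov geometry: foundations}, Graduate Studies in Mathematics 236, Amer. Math. Soc., 2024.

\bibitem{B1995} B.~H. Bowditch, \emph{Notes on locally $\mathrm{CAT}(1)$ spaces}, in: Geometric group theory (Columbus, OH, 1992), de Gruyter, 1995, 1--48.

\bibitem{BH1999} M.~R. Bridson and A.~Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem{B1992} B.~Burgeth, \emph{A Schwarz lemma for harmonic and hyperbolic-harmonic functions in higher dimensions}, Manuscripta Math. \textbf{77} (1992), 283--291.

\bibitem{FHW1994} M.~H. Freedman, Z.-X. He and Z.~Wang, \emph{M\"obius energy of knots and unknots}, Ann. of Math. (2) \textbf{139} (1994), 1--50.

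\bibitem{H2002} Z.-X. He, \emph{On the minimizers of the M\"obius cross energy of links}, Experiment. Math. \textbf{11} (2002), 244--248.

\bibitem{H1971} R.~A. Horn, \emph{On Fenchel's theorem}, Amer. Math. Monthly \textbf{78} (1971), 380--381.

\bibitem{K1995} W.~Klingenberg, \emph{Riemannian geometry}, second edition, de Gruyter, 1995.

\bibitem{LL2026} C.~Li and R.~Li, \emph{A gap theorem for the M\"obius cross energy near the Hopf link}, arXiv:2609.12102 (2026).

\bibitem{MN2014} F.~C. Marques and A.~Neves, \emph{Min-max theory and the Willmore conjecture}, Ann. of Math. (2) \textbf{179} (2014), 683--782.

\bibitem{N1997} S.~Nayatani, \emph{Patterson--Sullivan measure and conformally flat metrics}, Math. Z. \textbf{225} (1997), 115--131.

\bibitem{O1991} J.~O'Hara, \emph{Energy of a knot}, Topology \textbf{30} (1991), 241--247.

\bibitem{O1978} R.~Osserman, \emph{The isoperimetric inequality}, Bull. Amer. Math. Soc. \textbf{84} (1978), 1182--1238.

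\bibitem{R1968} Yu.~G. Reshetnyak, \emph{Inextensible mappings in a space of curvature no greater than $K$}, Siberian Math. J. \textbf{9} (1968), 683--689.

\bibitem{W2026} \emph{The Willmore conjecture for $2$-tori in the $n$-sphere}, preprint, arXiv:2612.14351 (2026).

\end{thebibliography}

\end{document}
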